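\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\R}{\mathbf R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\la}{\lessapprox}
\newcommand{\p}{\partial}
\allowdisplaybreaks

\begin{document}
\title[Mixing by gravity]{Infinite-time mixing by gravity in a viscous incompressible fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an incompressible viscous fluid of variable density in a square with free-slip walls, without density diffusion and without any force other than gravity. We prove that such a fluid can mix. There are bounded densities, arbitrarily close to a constant, which, released from rest, converge weakly to a stably stratified state and lose all but an arbitrarily small fraction of their variance in the limit. Hence the final state need not be a rearrangement of the initial one, and trajectories need not be precompact in $L^2$. The result holds for the nonhomogeneous Navier--Stokes equations, the Boussinesq equations and the Stokes-transport system. In the first part, we combine decaying normal modes of a stable layered fluid into a flow with very strong stretching. In the second part, we chain infinitely many such flows, by means of weighted energy estimates and a fixed point argument.
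\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the final state of a viscous incompressible fluid which moves under its own weight. The fluid fills the square $\Omega=(0,\pi)^2$, with horizontal variable $x$ and vertical variable $z$. Its density, velocity and pressure satisfy
\begin{equation}\label{EqPhys}
\begin{cases}
\p_t\tilde\rho+\tilde u\cdot\nabla\tilde\rho=0,\quad \operatorname{div}\tilde u=0&\text{in }\Omega,\\
\tilde\rho(\p_t\tilde u+\tilde u\cdot\nabla\tilde u)+\nabla\tilde p=\mu\Delta\tilde u-g\tilde\rho e_z&\text{in }\Omega,\\
\tilde u\cdot n=0,\quad\operatorname{curl}\tilde u=0&\text{on }\p\Omega,
\end{cases}
\end{equation}
where $\mu,g>0$. On flat walls, the last line is the stress-free condition.

A state of rest with heavy fluid above light fluid is unstable. This Rayleigh--Taylor instability was proved at the nonlinear level in \cite{HG03,JJN13}, and by Nguyen \cite{Ngu22} for a deep viscous ocean with a free surface. Those theorems follow a perturbation until it reaches a small fixed size. Much of the physical interest lies in what happens later, since buoyancy is expected to \emph{mix} the fluid. At every finite time, the density is a rearrangement of its initial value. Mixing can therefore only mean that a weak limit of $\tilde\rho(t)$ as $t\to\infty$ has smaller variance than $\tilde\rho(0)$.

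There is a heuristic reason to doubt that \eqref{EqPhys} can mix at all. The stirring dies out, since $\int_0^\infty\|\nabla\tilde u\|_{L^2}^2<\infty$, so that the mean strain accumulated up to time $t$ is $o(\sqrt t)$. Gravity, on the other hand, keeps acting, and it begins to separate a mixture of scale $\ell$ after a time of order $1/\ell$. A dying flow would thus have to refine the mixture faster than $1/t$, for ever.

Our goal is to show that this does happen (Theorem \ref{ThmMain}). The proof has four steps.
\begin{enumerate}
\item[Step 1.] From the normal modes of a stable layered fluid, we build a \emph{stirrer}: an approximate solution which relaxes to rest, and stretches most of the fluid by a huge factor on the way.
\item[Step 2.] We arrange infinitely many stirrers, each weaker and finer than the previous one. \emph{A priori} estimates show that a true solution follows them, if the remaining part of its density is well mixed.
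\item[Step 3.] Conversely, every flow which follows the stirrers keeps some density of fixed amplitude well mixed.
\item[Step 4.] A fixed point theorem closes the loop.
\end{enumerate}

Let us describe what was known. For the Boussinesq equations with stress-free walls, Doering, Wu, Zhao and Zheng \cite{DWZZ18} proved that the velocity tends to zero and that hydrostatic balance is reached in a weak sense; see also \cite{KMZ21,BCN23}. Near an affine stable profile, Dalibard, Guillod and Leblond \cite{DGL23} proved for the Stokes-transport system that the density converges strongly to its decreasing rearrangement. They pointed out that it is unclear whether this holds in general. The closest work is that of Jiang and Wang \cite{JW25} on the nonhomogeneous equations with no-slip walls. They show that every weak limit is hydrostatic, that it is either a rearrangement or has lost variance, and they compute the energy cost of such a loss. As far as we know, no solution with a loss of variance had been found, for any of these systems and either boundary condition.

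Growth of derivatives, or of the length and curvature of interfaces, is proved in \cite{KPY25,GGHSY26}, but such growth is compatible with strong convergence. The examples of actual mixing known to us are of three other kinds: passive scalars in a prescribed flow \cite{ACM19}, perturbations of a permanent shear flow \cite{BM15,MSZ22}, and non-unique weak solutions of the Euler or porous media equations \cite{Sze12,GKS21}.

Several of our tools are borrowed. High-order approximate solutions are used as in Grenier \cite{Gre00}. Successions of layers on separated scales appear in the blow-up constructions of C\'ordoba and Mart\'inez-Zoroa \cite{CM24}. Alternating shears and kicks give the standard map \cite{Chi79}, and discarding sets of summable measure is the idea behind Bowen's horseshoe \cite{Bow75}. The weak damping of one stable Stokes interface is studied in \cite{GGS22}, and decay is deduced from it by interpolation, as in \cite{DGL23}.

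Section \ref{SectMain} contains the main theorem. Step 1 is carried out in Section \ref{SectLinear}, Step 2 in Section \ref{SectEnergy}, and Steps 3 and 4 in Section \ref{SectMixing}. Standard facts are listed in Appendix \ref{AppUseful}. We write $a\lesssim b$ for $a\le Cb$. Sobolev norms of functions of $x$ alone are homogeneous norms on $\R/2\pi\bZ$.

\section{The governing equations and main results}\label{SectMain}

\subsection{Formulation}
Fix a reference density $\rho_*>0$ and write $\tilde\rho=\rho_*(1+\gamma\rho)$, with $\gamma=\mu^2/(g\rho_*^2)$. After a change of the unit of time, \eqref{EqPhys} becomes
\begin{equation}\label{EqNS}
\begin{cases}
\p_t\rho+u\cdot\nabla\rho=0,\quad\operatorname{div}u=0,\\
(1+\gamma\rho)(\p_tu+u\cdot\nabla u)-\Delta u+\nabla p=-\rho e_z,
\end{cases}
\end{equation}
with the same boundary conditions. We also allow $\gamma=0$, which gives the Boussinesq equations. Removing the first term of the second line gives the Stokes-transport system.

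We write $u=\nabla^\perp\psi=(-\psi_z,\psi_x)$, with $\psi=\Delta\psi=0$ on $\p\Omega$. Stream functions are extended to $2\pi$-periodic functions, odd in $x$ and in $z$. The Stokes flow generated by a density $\rho$ has stream function $\Delta^{-2}\p_x\rho$, where $\rho$ is extended evenly in $x$ and oddly in $z$. A solution is called \emph{strong} if $\rho$ is bounded and
\[
[u]:=\sup_I\big(\|\p_tu\|_{L^{100}(I\times\Omega)}+\|\nabla^2u\|_{L^{100}(I\times\Omega)}\big)<\infty,
\]
where $I$ ranges over time intervals of length one. The velocity is then bounded in $C^{1,0.95}$, and $\rho$ is carried by a flow of area-preserving diffeomorphisms.

\subsection{Main result}

\begin{theorem}\label{ThmMain}
Let $\gamma\ge0$. There is $\beta_0>0$ such that the following holds for all $\beta\in(0,\beta_0]$ and $\epsilon_0>0$. There exist $\rho_{\rm in}$ with $\|\rho_{\rm in}\|_{L^\infty}\le\beta$, a global strong solution of \eqref{EqNS} with $(\rho,u)(0)=(\rho_{\rm in},0)$, and a nonincreasing profile $\rho_\infty(z)$ with $0\le\rho_\infty\le\epsilon_0\beta$, such that $\|u(t)\|_{C^1}\to0$ and, for all $t\ge0$,
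\begin{equation}\label{EqMain}
\|\rho(t)-\rho_\infty\|_{H^{-1}(\Omega)}\le(1+t)^{-1/4},\qquad
\Big\|\rho(t)-\frac1{|\Omega|}\int_\Omega\rho_{\rm in}\Big\|_{L^2(\Omega)}\ge\frac\beta{400}.
\end{equation}
The same is true for the Stokes-transport system, where no initial velocity is prescribed.
\end{theorem}

If $\epsilon_0\le10^{-4}$, then $\rho_\infty$ is not a rearrangement of $\rho_{\rm in}$, and no sequence $\rho(t_n)$ with $t_n\to\infty$ converges in $L^2$. The fraction of the variance which survives in the limit is $O(\epsilon_0^2)$. Adding a third variable on which nothing depends gives the same result in a three-dimensional box.

The theorem is an existence statement. Our data are discontinuous, finely structured and specially chosen. We do not claim that mixing is generic, or that it occurs for smooth data or near a given Rayleigh--Taylor profile. No-slip walls and the free surface of \cite{Ngu22} are not treated.

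Let us explain how a stirrer works. Strong flat interfaces cut $\Omega$ into thin horizontal cells. In a thin cell, the relaxation of a long wave of tiny amplitude produces a large horizontal shear. By superposing many normal modes, we make this shear pause at $N$ prescribed times. A weak short wave relaxes in the middle of the cell. Its effect averages out while the shear is running, but it gives a vertical kick during each pause. Every kick followed by a shear stretches the fluid by a fixed power of the aspect ratio. The point is that $N$ is arbitrary, whereas the duration of the process and its sensitivity to errors are bounded by powers of the aspect ratio which do not depend on $N$. So the stretching can pay for the long wait until the next stirrer has acted. A stirrer which has finished leaves only flat stable interfaces, and they serve as cell walls for the next one.

\section{The linear analysis and the approximate solution}\label{SectLinear}

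In this section we work in one cell, rescaled to be $\R\times(0,\pi)$, with $\psi=\Delta\psi=0$ on its boundary. For a layered density $\sum_ja_j\one_{\{z<Z_j(t,x)\}}$, the Stokes-transport system reads
\begin{equation}\label{EqLayers}
\Delta^2\psi=\sum_ja_j\,\p_xZ_j\,\delta(z-Z_j),\qquad\p_tZ_j=\p_x[\psi(t,x,Z_j)].
\end{equation}
We call $a_j>0$ the \emph{strength} of the interface $Z_j$.

Fix integers $N,M\ge2$, and put $m=1000$, $Q=mN+1$. Let $\eta$ and $\nu$ be negative powers of $2$ with
\begin{equation}\label{EqSmall}
\eta\le\eta_0,\qquad\nu\le\eta^{C_*}.
\end{equation}
Here and in Subsection \ref{SubStretch}, constants may depend on $N$ and $M$, and $a\prec b$ means $a\le\eta^{-C}b$. We take $\eta_0\le1/(100Q)$ small. We take $C_*$ so large that each of the finitely many factors $\eta^{-C}$ which occur is at most $\nu^{-1/100}$. The interfaces lie near the levels
\[
y_0=\pi/2,\qquad y_j=\pi j\eta^2,\quad y_{-j}=\pi-y_j\quad(1\le j\le Q).
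\]

\subsection{A long wave with prescribed pauses}
For $p\in\R^Q$, set $p_{-j}=-p_j$ and $p_0=0$. The long-wave limit of the linearization of \eqref{EqLayers} is
\begin{equation}\label{EqLong}
\p_z^4\Phi=-\alpha\sum_jp_j\delta_{y_j},\qquad\Phi=\Phi_{zz}=0\ \text{ at }z=0,\pi,\qquad\dot p_j=\Phi(y_j).
\end{equation}
Thus $\dot p=-\mathsf Gp$, where $\mathsf G$ is $\alpha$ times a Green matrix of $\p_z^4$ on $(0,\pi/2)$. It is symmetric and positive definite. We fix $\alpha=\alpha(N)>0$ so that $\mathsf G\le1$. The function $\Phi$ is odd about $\pi/2$, so that
\begin{equation}\label{EqCubic}
\Phi=-bs-\tfrac16hs^3\quad\text{on }(y_Q,y_{-Q}),\qquad s=z-\pi/2,
\end{equation}
where $b$ and $h$ are linear forms in $p$. The horizontal shear is proportional to $h$.

\begin{lemma}\label{LemLong}
We have $\|\mathsf G^{-1}\|\prec1$. There is a solution of \eqref{EqLong} with $|p(0)|\prec1$ such that
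\begin{enumerate}
\item $h(t)$ lies in a compact subset of $C^\infty([0,N+1])$, independent of $\eta$, whose elements are positive except for zeros of order exactly $m$ at $t=1,\dots,N$;
\item $h(t)\gtrsim e^{-t}$ for $t\ge N+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that $h\ne0$ on every eigenvector. Suppose that $\mathsf Gp=\lambda p$ and $h=0$. Then $\p_z^4\Phi=(\alpha/\lambda)\sum_j\Phi(y_j)\delta_{y_j}$, and $\Phi=br$ for small $r=\pi/2-z$. If $b>0$, then $\Phi$ and its first three $r$-derivatives remain nonnegative as $r$ increases. This gives $\Phi\ge b\pi/2$ at $z=0$, which is impossible. The case $b<0$ is the same. If $b=0$, then $\Phi\equiv0$ and $p=0$.

As $\mathsf G$ is symmetric, it follows that the map $p(0)\mapsto(h(0),\dots,h^{(Q-1)}(0))$ is invertible. The entries of this map and of $\mathsf G$ are polynomials in $\eta$. Both determinants are nonzero polynomials, so both inverses have norm $\prec1$. Hence every solution of
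\[
(\p_t+\lambda_1)\cdots(\p_t+\lambda_Q)h=0
\]
with bounded Cauchy data comes from some $|p(0)|\prec1$. Here $\lambda_j\in(0,1]$ are the eigenvalues of $\mathsf G$.

By Rolle's theorem, a nonzero solution of such an equation of order $n$, with real $\lambda_j$, has at most $n-1$ real zeros counted with multiplicity. So there is exactly one solution with $h(0)=1$ which vanishes to order at least $m$ at $1,\dots,N$. These zeros have order exactly $m$, and there are no others. The solution depends continuously on $(\lambda_j)\in[0,1]^Q$. Since $m$ is even, (1) follows.

The function $(\p_t+\lambda_1)h$ solves an equation of order $Q-1$ and has $N(m-1)+N-1=Q-2$ zeros in $[1,N]$. It is positive just after $t=N$, hence on all of $(N,\infty)$. This gives (2).
\end{proof}

From now on, $p,\Phi,b,h$ refer to this solution.

\subsection{A short wave}
For $n\in\bZ$, let $G(n)$ be the matrix of the values at $(y_i,y_j)$, $|i|,|j|\le Q$, of the Green function of $(\p_z^2-n^2)^2$. It is positive definite. The quadratic form of its inverse is the minimum of $\|(\p_z^2-n^2)\chi\|_{L^2}^2$ over $\chi\in H^2\cap H_0^1$ with prescribed values $\chi(y_j)$. Therefore $\|G(n)^{-1}\|\le C_n\eta^{-6}$.

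Let $W$ be the minimizer for $n=1$, with $W(y_0)=-4$ and $W(y_j)=0$ for $j\ne0$. It is bounded in $H^2$ uniformly in $\eta$, and
\[
(\p_z^2-1)^2W=-a_0\delta_{y_0}+\sum_{j\ne0}c_j\delta_{y_j},\qquad1\lesssim a_0=4(G(1)^{-1})_{00}\lesssim1 .
\]
On each of the two intervals next to $y_0$, $W$ solves a fixed equation of order four, with Cauchy data bounded above and below. At each point one of $|W|,\dots,|W'''|$ is thus $\gtrsim1$, and we obtain
\begin{equation}\label{EqSublevel}
|\{z\in(y_Q,y_{-Q}):|W(z)|<\eta^3\}|\lesssim\eta .
\end{equation}

\subsection{The approximate solution}
We give the middle interface the strength $a_0$, and the others the strength $a_j=\alpha\kappa^{-2}$. Here and below,
\[
A=\nu^{-100},\qquad\varepsilon=\nu^{99},\qquad\kappa=\nu^{1000},
\]
\[
X=\kappa x,\qquad B(t)=\int_0^tb,\qquad\theta=x-AB(t)\sin X .
\]
The phase $\theta$ moves with the long wave at the level $y_0$, where the shear vanishes. The leading part of the flow is
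\begin{equation}\label{EqLeading}
\psi^\flat=A\,\Phi(t,z)\sin X+\varepsilon e^{-4t}W(z)\sin\theta .
\end{equation}

\begin{proposition}\label{PropCell}
There are $\lambda>0$ with $\lambda^{-1}\prec1$, and smooth functions $\bar\zeta_j(t,x)$ with the following properties. They are even and $2\pi/\kappa$-periodic in $x$, have mean zero, and vanish for $t\ge1/\kappa$. If $\bar Z_j=y_j+\bar\zeta_j$ and $\bar\psi$ is given by the first equation of \eqref{EqLayers}, then
\begin{gather}
\p_t\bar Z_j=\p_x[\bar\psi(t,x,\bar Z_j)]+r_j,\qquad|r_j|\le\nu^M,\label{EqResidual}\\
\|\bar\psi(t)-\psi^\flat(t)\|_{C^2}\le\nu^{196}e^{-\lambda t}.\label{EqClose}
\end{gather}
Moreover $|p(t)|\prec e^{-\lambda t}$, $|\p_t\p_x\bar\zeta_j|\prec A$, and
\begin{equation}\label{EqSizes}
\|\bar\zeta_0\|_{C^2}\prec\varepsilon e^{-\lambda t},\qquad
|\bar\zeta_j|\prec\kappa Ae^{-\lambda t},\quad\|\p_x\bar\zeta_j\|_{C^1}\prec\kappa^2Ae^{-\lambda t}\quad(j\ne0).
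\end{equation}
\end{proposition}

\begin{proof}
We look for displacements of the form
\[
\zeta_0=\varepsilon v(t,X,\theta),\qquad
\zeta_j=\kappa Ap_j(t)\cos X+\kappa\varepsilon P_j(t,X)+\kappa^2\varepsilon q_j(t,X,\theta)\quad(j\ne0),
\]
where $U=(v,P,q)$ is $2\pi$-periodic in $X$ and $\theta$, and $q_j$ has mean zero in $\theta$. On such functions, $\p_t$ acts as $\p_t-Ab\sin X\,\p_\theta$, and $\p_x$ acts as $\mathsf D=(1-\kappa AB\cos X)\p_\theta+\kappa\p_X$. Hence
\[
a_j\p_x\zeta_j=-\alpha Ap_j\sin X+\varepsilon F_j,\qquad F_0=a_0\mathsf Dv,\quad F_j=\alpha(\p_XP_j+\mathsf Dq_j).
\]
Let $F^0$ be $F$ with $\mathsf D$ replaced by $\p_\theta$. If $\mathcal G$ is the Green function of $\Delta^2$ in the cell, then
\begin{equation}\label{EqGreen}
\psi(x,z)=\sum_j\int_\R\mathcal G\big(y,z,Z_j(x-y)\big)\,(a_j\p_x\zeta_j)(x-y)\,dy .
\end{equation}
The function $\mathcal G(y,z,z')$ decays exponentially in $y$. Its only interior singularity is $\mathcal G_0(y,z-z')$, where $\mathcal G_0(y,Y)=\frac1{16\pi}(y^2+Y^2)\log(y^2+Y^2)$.

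\smallskip\noindent\textbf{Part 1. The equations for $U$.}
We claim that each integral in \eqref{EqGreen}, taken at $z=Z_i(x)$ and without the prefactor $A$ or $\varepsilon$, depends smoothly on $U$ and on the parameters $\varepsilon,\kappa,\kappa A$, up to their value $0$. Indeed, replacing $x$ by $x-y$ replaces $(X,\theta)$ by
\[
\Big(X-\kappa y,\ \theta-y+\kappa ABy\int_0^1\cos(X-r\kappa y)\,dr\Big).
\]
For $i\ne j$ the kernel is smooth, since the interfaces are at distance $\gtrsim\eta^2$. For $i=j$, we write $Z_i(x)-Z_i(x-y)=y\mathsf q$ with $\mathsf q=\int_0^1\p_x\zeta_i(x-ry)\,dr$, and we note that
\[
16\pi\,\mathcal G_0(y,y\mathsf q)=y^2(1+\mathsf q^2)\big(\log y^2+\log(1+\mathsf q^2)\big)
\]
is smooth in $\mathsf q$. This proves the claim. Each derivative costs at most a power of $1/\eta$ and finitely many derivatives of $U$.

We denote by $\cR$ any expression which is smooth in $(\nu,U)$ in this sense, vanishes when $p=0$ and $U=0$, and whose Taylor coefficients at $\nu=0$ map trigonometric polynomials in $(X,\theta)$ to trigonometric polynomials. Since $\kappa A^2=\nu^{800}$, the claim gives
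\[
\psi(x,Z_i)=A\Phi(t,Z_i^*)\sin X+\varepsilon(GF^0)_i+\varepsilon\nu^{98}\cR .
\]
Here $Z_0^*=Z_0$, $Z_i^*=y_i$ for $i\ne0$, and $G$ acts as $G(n)$ on the mode $e^{\mathrm in\theta}$.

We insert this in the second equation of \eqref{EqLayers}. For $i=0$, \eqref{EqCubic} gives $\Phi(t,Z_0)=-\varepsilon bv-\varepsilon^3hv^3/6$. The large terms $-\varepsilon Ab\sin X\,\p_\theta v$ on the two sides cancel, and $A\varepsilon^2=\nu^{98}$. For $i\ne0$, the terms of size $\kappa A$ cancel by \eqref{EqLong}. We then separate the mean in $\theta$, on which $\mathsf D$ acts as $\kappa\p_X$. The result is
\begin{equation}\label{EqProfile}
\begin{cases}
\p_tv=\p_\theta(GF^0)_0+\nu^{98}\cR,\\
\p_tP_i=\alpha\sum_{j\ne0}G(0)_{ij}\p_X^2P_j+\nu^{98}\cR&(i\ne0),\\
0=\p_\theta(GF^0)_i+\nu^{98}\cR&(i\ne0),
\end{cases}
\end{equation}
where the last remainder has mean zero in $\theta$.

\smallskip\noindent\textbf{Part 2. The expansion.}
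At $\nu=0$, a solution $U_0$ of \eqref{EqProfile} is $v=e^{-4t}\cos\theta$, $P=0$, $\alpha q_j=-c_jv$. For it, $(GF^0)_i=e^{-4t}W(y_i)\sin\theta$. We take
\[
U=U_0+\sum_{l=98}^{M+200}\nu^lU_l .
\]
Each $U_l$ must solve the linear part of \eqref{EqProfile}, with a source which is a trigonometric polynomial determined by the previous terms. Consider the mode $e^{\mathrm i(n'X+n\theta)}$.
\begin{itemize}
\item If $n\ne0$, the third equation gives $q$ in terms of $v$ and the source. The first one becomes $\dot v=-a_0n^2v/(G(n)^{-1})_{00}+\text{source}$. We solve it with zero initial value.
\item If $n=0$ and $n'\ne0$, the equation for $P$ is damped, and we solve it with zero initial value.
\item The remaining equations say that a time derivative equals the source. We integrate them from $t=+\infty$.
\end{itemize}
Only finitely many modes occur. Let $4\lambda$ be the least of their damping rates and of the eigenvalues of $\mathsf G$, so that $\lambda^{-1}\prec1$. By induction, $U_l$ and any fixed number of its derivatives are $\prec e^{-2\lambda t}$, and $U_l$ is even in $(X,\theta)$. By Taylor's formula, the residual in \eqref{EqLayers} is $\prec\nu^{M+200}e^{-2\lambda t}$.

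The $x$-mean of $\zeta_j$ tends to zero, and its derivative is the mean of the residual. So this mean obeys the same bound, and we subtract it. Finally we cut $\zeta_j$ off smoothly between $t=1/(2\kappa)$ and $t=1/\kappa$, where it is smaller than any power of $\nu$. This defines $\bar\zeta_j$, and \eqref{EqResidual} and \eqref{EqSizes} hold.

For \eqref{EqClose} we use \eqref{EqGreen} and the bounds $|\nabla^2\mathcal G|\lesssim1+|\log|y||$ and $|\p_{z'}\nabla^2\mathcal G|\lesssim|y|^{-1}$ for $|y|\le1$. Replacing $\bar Z_j$ by $y_j$ in the kernel costs $(\varepsilon^2+\kappa A^2)|\log\nu|$ in $C^2$. Replacing $U$ by $U_0$ costs $\varepsilon\nu^{98}$, and freezing the slow variable costs $\kappa A$. All these bounds hold up to a factor $\prec e^{-2\lambda t}$, and what remains is $\psi^\flat$.
\end{proof}

\section{A priori energy estimates}\label{SectEnergy}

\subsection{The sequence of stirrers}
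Let $L$ be a large absolute integer, and put $N=4000L^4$, $M=10^4L$. We choose $\eta_1$ small, and then $\nu_1$ small depending also on $\beta$ and $\epsilon_0$. For $k\ge1$ we set
\[
\eta_{k+1}=\eta_k/2,\qquad\nu_{k+1}=\nu_k^L,\qquad\kappa_k=\nu_k^{1000},\qquad\tau_k=\kappa_k^{-L},\qquad T_k=\tau_k^{5/2},
\]
\[
J_k=[\tau_k,\tau_{k+1}],\qquad I_k=[\tau_k,\tau_k+T_k/\kappa_k]\subset J_k .
\]
Condition \eqref{EqSmall} then holds for every $k$. It is convenient to start the evolution at $t=\tau_1$.

On $J_k$ we usually drop the index $k$. We write $a\la b$ if $a\le\kappa^{-C}b$, where $C$ is \emph{absolute}; in particular it does not depend on $L,N,M,k$. Since $\kappa^{-1}=\tau^{1/L}$, a quantity which is $\la\tau^{-c}$, with $c>0$ absolute, is smaller than any given absolute power of $\kappa$ when $L$ is large. We use this finitely many times. Two absolute exponents $C_1$ and $C_2$ will be fixed below, before $L$.

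We apply Proposition \ref{PropCell} with $(\eta_k,\nu_k)$ in the \emph{cell variables} $((t-\tau)/T,x/\kappa,z/\kappa)$. We multiply stream functions by $\kappa^2/T$ and strengths by $1/(\kappa T)$, which preserves \eqref{EqLayers}. We then fill $\Omega$ with $1/\kappa$ cells, by reflecting the interfaces across the lines $z\in\pi\kappa\bZ$ and extending $\bar\psi$ oddly. This also preserves \eqref{EqLayers}. The interfaces obtained are called \emph{active} during $I_k$.

The levels of the earlier stages belong to $\pi\kappa\bZ$. On each other line $z\in\pi\kappa\bZ\cap(0,\pi)$ we add a horizontal interface of strength $\kappa^{-C_2}/T$. All these new interfaces form \emph{stage $k$}. We denote by $z_j$ the level of the interface $\bar Z_j$, and we put
\[
\bar\rho^k(t)=\sum_{j\text{ of stage }k}a_j\one_{\{z<\bar Z_j(t,x)\}},\qquad\rho_\infty=\sum_{\text{all }j}a_j\one_{\{z<z_j\}} .
\]
We have $0\le\bar\rho^k\la1/T$. So $\rho_\infty$ is nonincreasing, and it is as small as we wish if $\nu_1$ is small.

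On $J_k$, the index $j$ runs over the stages $1,\dots,k$. There are at most $\kappa^{-2}$ such interfaces, their levels are at least $\pi\eta^2\kappa$ apart, and $a_j\ge1/T$. An interface which is not active is called \emph{flat}; for it, $\bar Z_j=z_j$, $\bar\psi(\cdot,z_j)=0$ and $r_j=0$. The lines $z\in\pi\kappa\bZ\cap(0,\pi)$ all carry flat interfaces of strength at least $\kappa^{-C_2}/T$. After $I_k$, all interfaces are flat and $\bar\psi=0$. For active $j$,
\begin{equation}\label{EqCrude}
a_j+\|\bar\psi\|_{C^{2,0.95}}+\|\p_t\p_x\bar Z_j\|_{L^\infty}\la1/T,\qquad\|\bar Z_j\|_{C^2}\la1,\qquad|r_j|\le\tau^{-10}.
\end{equation}

For a graph $Z$, let $\fm(Z)=\|\p_xZ\|_{L^\infty}$ and $\fq(Z)=\int_{-1}^1\|Z-Z(\cdot-y)\|_{L^\infty}|y|^{-1}dy$. Although the shear is large, we have
\begin{equation}\label{EqGentle}
\int_{I_k}\max_j\Big\{\sup_x\big(|\bar\psi_{xz}|+\fm(\bar Z_j)|\bar\psi_{zz}|\big)(x,\bar Z_j)+a_j\fm(\bar Z_j)\big(\fq(\bar Z_j)+\kappa\fm(\bar Z_j)\big)\Big\}\,dt\le\nu^2 .
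\end{equation}
To check this, we use \eqref{EqClose} and \eqref{EqSizes} in cell variables, and ignore factors $\prec|\log\nu|e^{-\lambda t}$. The first term is at most $\kappa A+\varepsilon$. On a middle interface, the second is at most $A\varepsilon^2$, because $\Phi_{zz}(y_0)=0$, and the third is at most $\varepsilon^2$. On the other active interfaces both are at most $\kappa A^2$.

Now fix $K\ge1$. Let $\cU$ be the set of divergence-free fields on $[\tau_1,\tau_{K+1}]$ which satisfy the boundary conditions, $u(\tau_1)=0$ and $[u]\le C_0\beta$. The absolute constant $C_0$ is fixed in Subsection \ref{SubProof}. For $u\in\cU$, let $\rho^k$ be the function transported by $u$, forward and backward in time, with
\[
\rho^k(\tau_k)=\bar\rho^k(\tau_k).
\]
Thus each stirrer is in place exactly when its turn comes. A function $f$ transported by $u$ is called \emph{admissible} if $|f|\le\beta/2$ and
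\begin{equation}\label{EqAdm}
\|f(t)\|_*:=\sup_{\|\nabla\chi\|_{L^\infty}\le1}\int_\Omega f(t)\chi\le\tau_{k+1}^{-L}\qquad(t\in J_k,\ k\le K).
\end{equation}
Finally, let $\Omega_k$ be the part of $\Omega$ where $\operatorname{dist}(z,\frac\pi2\kappa_k\bZ)\ge2\eta_k\kappa_k$.

\begin{proposition}\label{PropEnergy}
Let $\beta$ be small, depending only on $\gamma$. Suppose that $u\in\cU$, that $f$ is admissible, and that $u$ and $\rho=f+\sum_{k\le K}\rho^k$ solve \eqref{EqNS}. Then
\begin{equation}\label{EqFollow}
\int_{J_k}\|\psi-\bar\psi\|_{C^2(\Omega_k)}\,dt<\tau_k^{-1/10}\qquad(1\le k\le K),
\end{equation}
\begin{equation}\label{EqWeakConv}
\|\rho(t)-\rho_\infty\|_{H^{-1}}\le t^{-1/4},\qquad\int_{\tau_1}^{\tau_{K+1}}\|\nabla u\|_{L^2}^2\,dt\le1 .
\end{equation}
\end{proposition}

\noindent\textbf{Strategy of the proof.}
We use a continuity argument. On $J_k$, let $Z_j$ be the interfaces of $\rho_I=\rho^1+\dots+\rho^k$, and let $\rho_R=\rho-\rho_I$. We split
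\[
\psi=\psi_I+\psi_e,\qquad\psi_e=\psi_R+w,\qquad\psi_I=\Delta^{-2}\p_x\rho_I,\quad\psi_R=\Delta^{-2}\p_x\rho_R .
\]
This defines $w$, which is the effect of inertia. The later stirrers are weak and $f$ is well mixed, so \eqref{EqAdm} and \eqref{EqInterp} give
\begin{equation}\label{EqRest}
\|\psi_R\|_{C^{2,0.95}}+\|\rho_R\|_{W^{-1,40}}\le\tau_{k+1}^{-9/4}.
\end{equation}
The errors are $d_j=Z_j-\bar Z_j$, which has mean zero, and $\varphi=\psi-\bar\psi$. We define
\[
E=\frac12\sum_ja_j\|d_j\|_{L^2(0,\pi)}^2,\qquad D=\|\Delta\varphi\|_{L^2(\Omega)}^2,\qquad\cD=D+\|\psi_e\|_{C^{2,0.95}}^2,
\]
and the weight
\[
\omega(t)=\min\big\{\tau_{k+1}^3,\ \tau_k^3\max(1,t/\tau_k^{11/4})^{7/2}\big\}\qquad(t\in J_k).
\]
Both $E$ and $\omega$ are continuous across the times $\tau_k$. We have $E(\tau_1)=0$, $0\le\omega'\le\frac72\omega/t$ and $\omega\ge t^{12/11}$.

We assume that, up to some time $t_*$, the interfaces are graphs and
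\begin{equation}\label{EqBoot}
\omega(t)E(t)+\int_{\tau_1}^t\omega\cD\le1,\qquad\|Z_j(t)-z_j\|_{H^{1.9}}\le\kappa_k^{-C_1}\quad(t\in J_k).
\end{equation}
We shall improve both bounds by a factor $2$. Until Subsection \ref{SubClose}, all times are at most $t_*$. From \eqref{EqBoot} we get $\|d_j\|_{L^2}\lesssim(TE)^{1/2}\le\tau^{-1/4}$. By interpolation and the Cauchy--Schwarz inequality,
\begin{equation}\label{EqTiny}
\|d_j\|_{C^1}+\|d_j\|_{H^{1.7}}\la\tau^{-1/40},\qquad\int_{J_k}\sqrt\cD\le\Big(\int_{J_k}\omega^{-1}\Big)^{1/2}\lesssim\tau^{-1/8}.
\end{equation}
In particular the slopes are small and $|Z_j-z_j|<\eta^2\kappa/4$. The flow is of class $C^{1,0.95}$. So the interfaces remain graphs a little beyond $t_*$, and they are continuous in time with values in $H^{1.9}$.

\subsection{Estimates of the inertial terms}

\begin{lemma}\label{LemInertia}
There holds $\int_{\tau_1}^t\omega\|\psi_e\|_{C^{2,0.95}}^2\lesssim\beta^2\int_{\tau_1}^t\omega D+\tau_1^{-1/2}$.
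\end{lemma}

\begin{proof}
The contribution of $\psi_R$ is bounded by \eqref{EqRest}. Let $u_S=\nabla^\perp\Delta^{-2}\p_x\rho$. The field $u_w=\nabla^\perp w=u-u_S$ solves
\[
\p_tu_w-\Delta u_w+\nabla p_w=-\gamma\rho\,\p_tu_w-(1+\gamma\rho)R,\qquad R=\p_tu_S+u\cdot\nabla u .
\]
Its initial value $-u_S(\tau_1)$ is $\la1/T_1$ in $C^{1,0.95}$. We apply \eqref{EqMaxReg} to $\omega^{1/2}u_w$. The terms containing $\gamma\rho\,\p_tu_w$ and $\omega'$ are absorbed, because $\gamma\beta$ and $1/\tau_1$ are small. Since $W^{3,40}\subset C^{2,0.95}$, it remains to estimate $\int\omega\|R\|_{L^{40}}^2$.

Let $\bar u=\nabla^\perp\bar\psi$, and let $\rho_F$ be the sum of $a_j\one_{\{z<z_j\}}$ over flat $j$. Then $\operatorname{div}(\rho_F\bar u)=0$, so that
\[
-\p_t\rho=\operatorname{div}\big(\rho\nabla^\perp\varphi+(\rho_I-\rho_F)\bar u+\rho_R\bar u\big).
\]
The norm $\|\p_tu_S\|_{L^{40}}$ is bounded by the $W^{-1,40}$ norm of the field in brackets. We have $L^2\subset W^{-1,40}$ and $\|\rho_I-\rho_F\|_{L^2}\la E^{1/4}+1/T\la\tau^{-3/4}$. For the convective term,
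\[
\|u\cdot\nabla u\|_{L^{40}}\lesssim\|u\|_{H^1}\|\nabla u\|_{L^\infty}\lesssim\beta^{2/3}\|u\|_{H^1}^{4/3},\qquad\|u\|_{H^1}\lesssim\sqrt D+\|\bar\psi\|_{H^2},
\]
and $\sqrt D\lesssim\beta$. With \eqref{EqCrude} and \eqref{EqRest}, we obtain
\[
\|R\|_{L^{40}}\le C\beta\sqrt D+\kappa^{-C}\tau^{-3/4}T^{-1}\one_{I_k}.
\]
The last term contributes $\la\tau^{3-3/2}T^{-1}=\tau^{-1}$ on $J_k$. We conclude by summing over $k$.
\end{proof}

\subsection{Estimates of the potential energy}

\begin{lemma}\label{LemEnergy}
If $C_2$ is large enough, there is a continuous function $Y$, with $|Y|\le\kappa E$, which vanishes outside the interiors of the intervals $I_k$, such that on $J_k$
\[
\frac d{dt}(E-Y)+\frac D2\le\|\Delta\psi_e\|_{L^2}^2+\mathsf nE+\tau^{-10}\one_{I_k},\qquad\mathsf n\ge0,\quad\int_{J_k}\mathsf n\le\nu .
\]
\end{lemma}

\begin{proof}
We write $\varphi(Z)$ for $\varphi(t,x,Z(t,x))$, and a prime for $\p_x$. Let $\Psi_j(x,y)=\bar\psi(x,\bar Z_j+y)-\bar\psi(x,\bar Z_j)$. Then
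\begin{gather}
\p_td_j=\p_x\big[\varphi(Z_j)+\Psi_j(x,d_j)\big]-r_j,\label{EqDiff}\\
\int_\Omega\Delta(\varphi-\psi_e)\Delta\chi=\sum_ja_j\int\big(Z_j'\chi(Z_j)-\bar Z_j'\chi(\bar Z_j)\big)dx\qquad(\chi\in H^2\cap H_0^1).\label{EqWeak}
\end{gather}
We multiply \eqref{EqDiff} by $a_jd_j$, and we take $\chi=\varphi$ in \eqref{EqWeak}. This gives
\[
\begin{split}
\frac{dE}{dt}+D={}&\int_\Omega\Delta\psi_e\Delta\varphi+\sum_ja_j\int\!\!\int_0^{d_j}\p_x\Psi_j\,dy\,dx-\sum_ja_j\int d_jr_j\,dx+S,\\
S={}&\sum_{j\text{ active}}a_j\int\bar Z_j'\big(\varphi(Z_j)-\varphi(\bar Z_j)\big)dx .
\end{split}
\]
The first term is at most $D/4+\|\Delta\psi_e\|_{L^2}^2$, and the others vanish after $I_k$. We have $\p_x\Psi_j(x,0)=0$ and $\p_y\p_x\Psi_j=\bar\psi_{xz}+\bar Z_j'\bar\psi_{zz}$. By \eqref{EqCrude}, \eqref{EqGentle} and \eqref{EqTiny}, the second term is thus at most $E$ times a function of integral $\lesssim\nu^2$. The third is at most $\kappa^2E/T+\tau^{-11}$.

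To estimate $S$ we use the strength of the cell walls. Let $Z_-<Z_+$ be the two walls of the cell of an active $j$, and $d_\pm$ their errors, with $d_\pm=0$ on $\p\Omega$. Between these walls,
\begin{equation}\label{EqMean}
\varphi_z=\frac{\varphi(Z_+)-\varphi(Z_-)}{Z_+-Z_-}+O\big(\kappa^{1/2}\|\varphi_{zz}(x,\cdot)\|_{L^2(Z_-,Z_+)}\big).
\end{equation}
The last term contributes to $S$ at most $D/8+CQE\max_ja_j\kappa\fm(\bar Z_j)^2$, which \eqref{EqGentle} allows.

The quotient in \eqref{EqMean} is almost a time derivative. Put $\Theta_j=(\pi\kappa)^{-1}\int_0^x(d_+-d_-)$. Equation \eqref{EqDiff} for the walls gives
\[
\pi\kappa\,\p_t\Theta_j=\varphi(Z_+)-\varphi(Z_-)+\bar\psi(Z_+)-\bar\psi(Z_-).
\]
So the quotient is $\p_t\Theta_j$ plus an error which is $\la\tau^{-1/40}\sqrt D+T^{-1}\sum_\pm\|d_\pm\|_{L^2}$ in $L^2$. We set
\[
Y=\sum_{j\text{ active}}a_j\int\bar Z_j'd_j\Theta_j\,dx .
\]
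It vanishes at both ends of $I_k$, since $d_j=0$ at the first and $\bar Z_j'=0$ at the second. The contribution of $\p_t\Theta_j$ to $S$ is
\[
\frac{dY}{dt}-\sum_{j\text{ active}}a_j\int\big(d_j\p_t\bar Z_j'+\bar Z_j'\p_td_j\big)\Theta_j\,dx .
\]
By the definition of $E$, by \eqref{EqDiff} and by the trace theorem,
\[
\|d_\pm\|_{L^2}+\|\Theta_j\|_{H^1}\la\kappa^{C_2/2}\sqrt{TE},\qquad\|\p_td_j\|_{H^{-1}}\la\sqrt D+\sqrt{E/T}+\tau^{-10}.
\]
Recall that $\|d_j\|_{L^2}\lesssim\sqrt{TE}$ and $a_j\la1/T$. Hence $|Y|\la\kappa^{C_2/2}E$, and the remaining terms of $S-dY/dt$ are
\[
\la(\kappa^{C_2/2}+\tau^{-1/40})(D+E/T+\tau^{-20}).
\]
The powers of $\kappa^{-1}$ which multiply $\kappa^{C_2/2}$ do not depend on $C_1$ or $C_2$. We choose $C_2$ so that, for large $L$, the whole prefactor is at most $\kappa^2$. As $|I_k|=T/\kappa$, the lemma follows.
\end{proof}

\begin{lemma}\label{LemCoercive}
For every flat $j$, we have $a_j\|d_j\|_{H^{-1/2}}\la\sqrt\cD$. Consequently, for $t\in J_k\setminus I_k$,
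\begin{equation}\label{EqLoj}
E\le\frac{t\,\cD}{100}+\kappa^{-C}T^{2.8}t^{-3.8}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi_0(x)$ be odd with $\|\chi_0\|_{H^{3/2}}=1$. We extend it from the line $z=z_j$ to a function $\chi$ supported in $|z-z_j|<\eta^2\kappa$, with $\|\chi\|_{H^2}\la1$. The right side of \eqref{EqWeak} is then
\[
-a_j\int\!\!\int_{z_j}^{Z_j}\chi_x\,dz\,dx=-a_j\int d_j\chi_0'\,dx+O\big(a_j\|\chi\|_{H^2}\|d_j\|_{L^3}^{3/2}\big).
\]
We have $\|d_j\|_{L^3}^{3/2}\lesssim\|d_j\|_{H^{1/6}}^{3/2}\lesssim\|d_j\|_{H^{-1/2}}\|d_j\|_{H^{3/2}}^{1/2}$. We take the supremum over $\chi_0$ and absorb the error by \eqref{EqTiny}. This proves the first assertion. For the second, we use \eqref{EqBoot} and
\[
\|d_j\|_{L^2}^2\lesssim R\|d_j\|_{H^{-1/2}}^2+R^{-3.8}\|d_j\|_{H^{1.9}}^2
\]
with $R=\kappa^Ca_jt$ and $C$ large, and we recall that $a_j\ge1/T$.
\end{proof}

\subsection{Estimates of the interfaces}

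\begin{lemma}\label{LemInterface}
If $C_1$ is large enough, then $\|Z_j-z_j\|_{H^{1.9}}\le\frac12\kappa^{-C_1}$ on $J_k$.
\end{lemma}

\begin{proof}
We fix $j$, and write $Z=Z_j$, $a=a_j$, $\zeta=Z-z_j$, $\sigma=\p_x\zeta$, $\fm=\fm(Z)\le1$, $\fq=\fq(Z)$ and $\mathsf N=\|\zeta\|_{H^{1.9}}$. The slope solves $\p_t\sigma=\p_x^2[\psi(x,Z)]$. Let $\chi$ be an even cut-off supported in $(-1,1)$ and equal to $1$ near $0$. We split $\psi=\psi^s+\Xi$, where
\[
\psi^s(x,z)=a\int\chi(y)\,\mathcal G_0\big(y,z-Z(x-y)\big)\,\sigma(x-y)\,dy .
\]

\smallskip\noindent\textbf{Part 1. The self-induced field.}
Let $\mathsf k(y)=\chi(y)\mathcal G_0(y,0)$. An integration by parts gives
\[
\psi^s=-a\int\big(Y\mathsf k'(y)+n(y,Y)\big)\Big|_{Y=z-Z(x-y)}dy,\qquad
n=\p_y\Big[\chi(y)\int_0^Y\big(\mathcal G_0(y,r)-\mathcal G_0(y,0)\big)dr\Big].
\]
Where $\chi=1$, we have $n=\frac{y^2}{8\pi}\int_0^{\mathsf q}\log(1+r^2)\,dr$ with $\mathsf q=Y/y$. Hence $n_{YY}$ and $n_{yY}$ are smooth functions of $(y,\mathsf q)$, divisible by $\mathsf q$ and $\mathsf q^2$ respectively.

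On the interface $Y=\zeta(x)-\zeta(x-y)$, so that $|\mathsf q|\le\fm$. Put $\tilde\sigma=\sigma(x)-\sigma(x-y)$. We differentiate twice, and integrate by parts in $y$ the term containing $\sigma'(x-y)=\p_y\tilde\sigma$. This gives
\[
\p_x^2[\psi^s(x,Z)]=a\,\mathsf k''*\sigma+c\,\p_x\sigma+\Gamma,
\]
\[
c=\psi^s_z(x,Z)=-a\int n_Y\,dy,\qquad\Gamma=-a\int\big(n_{yY}+\sigma(x)n_{YY}\big)\tilde\sigma\,dy .
\]
The identity extends from smooth $\zeta$ to $\zeta\in C^{1,0.95}$ by approximation. The symbol of $\mathsf k''*$ at frequency $l$ is $-1/(4|l|)$, up to a rapidly decreasing term. We also have $\p_xc=-a\int n_{YY}\tilde\sigma\,dy$, $\psi^s_{zz}=-a\int n_{YY}\,dy$ and $\psi^s_{xz}=\p_xc-\sigma\psi^s_{zz}$ on the interface. Therefore
\begin{equation}\label{EqSelf}
|\p_xc|+\big(|\psi^s_{xz}|+\fm|\psi^s_{zz}|\big)(x,Z)\lesssim a\fm\fq .
\end{equation}
Using first differences, and $\|\mathsf q\|_{H^{0.9}}\lesssim|y|^{-0.88}\|\zeta\|_{H^{1.02}}$, we obtain
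\[
\|\Gamma\|_{H^{0.9}}\lesssim a\fm\fq\,\mathsf N+a\fm^2\|\zeta\|_{H^{1.02}} .
\]

\smallskip\noindent\textbf{Part 2. The remaining field.}
Let $\chi_1(z)$ be a cut-off supported in $|z-z_j|<\eta^2\kappa$ and equal to $1$ on half of that strip. Define $\mathcal T\Psi=\Psi-(\chi\mathcal G_0)*(\chi_1\Delta^2\Psi)$. Then $\Xi=\mathcal T\psi_I+\psi_e$. The distribution $\Delta^2(\chi\mathcal G_0)$ is a Dirac mass plus a smooth function. By interior regularity, $\mathcal T$ maps $H^2$ to $C^3(|z-z_j|\le\eta^2\kappa/4)$ with norm $\la1$. In that strip we thus have
\[
\|\Xi-\mathcal T\bar\psi\|_{C^{2,0.95}}\la\sqrt\cD,\qquad\|\mathcal T\bar\psi\|_{C^3}\la T^{-1}\one_{I_k}.
\]
Let $\mathfrak s=\sup_x(|\Xi_{xz}|+\fm|\Xi_{zz}|)(x,Z)$. We claim that $\int_{J_k}\mathfrak s\le1$. By \eqref{EqTiny}, replacing $(\Xi,Z)$ by $(\mathcal T\bar\psi,\bar Z_j)$ changes this integral by $\la\tau^{-1/40}$. Now $\mathcal T\bar\psi$ is $\bar\psi$ minus the self-induced field of $\bar Z_j$, so the claim follows from \eqref{EqGentle} and \eqref{EqSelf}. Next,
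\[
\p_x^2[\Xi(x,Z)]=\Xi_z\,\p_x\sigma+\big(\Xi_{xx}+2\Xi_{xz}\sigma+\Xi_{zz}\sigma^2\big),
\]
and the bracket is $\lesssim\mathfrak s\mathsf N+\|\Xi\|_{C^{2,0.95}}$ in $H^{0.9}$.

\smallskip\noindent\textbf{Part 3. Conclusion.}
The transport coefficient $c+\Xi_z(x,Z)$ has derivative $\lesssim\mathfrak s+a\fm\fq$. By \eqref{EqTransport},
\begin{equation}\label{EqHigh}
\frac d{dt}\mathsf N^2+\frac a2\|\zeta\|_{H^{1.4}}^2\lesssim(\mathfrak s+a\fm\fq)\mathsf N^2+\big(a\fm^2\|\zeta\|_{H^{1.02}}+\|\Xi\|_{C^{2,0.95}}\big)\mathsf N+a\|\zeta\|_{H^{-1/2}}^2 .
\end{equation}
While $j$ is active, we have $a\la1/T$ and $\|\zeta\|_{H^{1.02}}\le\|\bar Z_j-z_j\|_{H^{1.02}}+1$. Moreover $\int_{I_k}a\fm\fq\le1$, by \eqref{EqGentle} and \eqref{EqTiny}.

While $j$ is flat, we have $\zeta=d_j$. So $\mathsf S=\|\zeta\|_{H^{1.4}}$ and $\mathsf L=\|\zeta\|_{H^{-1/2}}$ are at most $1$. By interpolation and \eqref{EqBoot},
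\[
\fm\lesssim\|\zeta\|_{H^{1.55}}\la\mathsf S^{0.7},\qquad\fq\lesssim\|\zeta\|_{H^{0.64}}\le\mathsf S^{0.6}\mathsf L^{0.4},\qquad\|\zeta\|_{H^{1.02}}\le\mathsf S^{0.8}\mathsf L^{0.2}.
\]
The terms containing $a$ on the right of \eqref{EqHigh} are thus $\la a(\mathsf S^{1.2}\mathsf L^{0.4}+\mathsf S^{1.6}\mathsf L^{0.2}+\mathsf L)$. By Young's inequality they are at most $a\mathsf S^2/2+\kappa^{-C}a\mathsf L$, and $a\mathsf L\la\sqrt\cD$ by Lemma \ref{LemCoercive}.

In both cases we arrive at
\[
\frac d{dt}\mathsf N^2\le\mathsf n_1\mathsf N^2+\kappa^{-C_3}T^{-1}\one_{I_k}(1+\mathsf N)+\kappa^{-C}\sqrt\cD,\qquad\int_{J_k}\mathsf n_1\lesssim1,
\]
where $C_3$ does not depend on $C_1$. The last term has integral at most $1$. Increasing $C_3$, we also have $\mathsf N(\tau_k)\le\kappa^{-C_3}$. For new interfaces this follows from \eqref{EqCrude}, and for old ones from $\kappa_{k-1}^{-C_1}\le\kappa_k^{-1}$. Gronwall's inequality gives $\mathsf N\le\kappa^{-C_3-2}$, and we take $C_1=C_3+3$.
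\end{proof}

\subsection{Proof of Proposition \ref{PropEnergy}}\label{SubClose}
We multiply the inequality of Lemma \ref{LemEnergy} by $\omega$. On $J_k$, the derivative $\omega'$ vanishes for $t<\tau^{11/4}$, hence on $I_k$. For later times, \eqref{EqLoj} gives
\[
\omega'E\le\frac{\omega\cD}{20}+\kappa^{-C}\omega T^{2.8}t^{-4.8},\qquad
\int_{\tau^{11/4}}^{\tau_{k+1}}\omega T^{2.8}t^{-4.8}\,dt\lesssim\tau^{3+7-10.45}=\tau^{-0.45}.
\]
Integrating from $\tau_1$, and using $\omega E\le1$ in the term $\mathsf n\omega E$, we find
\[
\frac12\omega E+\frac14\int\omega D\lesssim\int\omega\|\psi_e\|_{C^{2,0.95}}^2+\sum_k(\nu_k+\tau_k^{-1/3}).
\]
By Lemma \ref{LemInertia}, for small $\beta$ and $\nu_1$ this implies $\omega E+\int\omega\cD\le1/2$. Together with Lemma \ref{LemInterface}, it shows that \eqref{EqBoot} holds up to $\tau_{K+1}$.

The function $\varphi-\psi_e=\psi_I-\bar\psi$ is biharmonic within distance $\eta\kappa/2$ of $\Omega_k$. Hence $\|\varphi\|_{C^2(\Omega_k)}\la\sqrt\cD$, and \eqref{EqFollow} follows from \eqref{EqTiny}. Next,
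\[
\|\rho-\rho_\infty\|_{H^{-1}}\la E^{1/4}+T^{-1}\one_{I_k}+\tau_{k+1}^{-9/4}\la t^{-3/11},
\]
which gives the first bound in \eqref{EqWeakConv}. The second follows from $\int D\le\tau_1^{-3}$ and $\int_{I_k}\|\bar\psi\|_{H^2}^2\la1/T$. \qed

\section{Nonlinear mixing}\label{SectMixing}

\subsection{Stretching by one stirrer}\label{SubStretch}
We return to the cell variables and the conventions of Section \ref{SectLinear}. Let $\mathcal N_r$ be the set of $z$ at distance at least $r\eta$ from $\{0,\pi/2,\pi\}$. We consider a flow on $[0,t_1]$, with $t_1\ge N+1$, such that
\begin{equation}\label{EqNear}
\int_0^{t_1}\|\psi-\psi^\flat\|_{C^2(\R\times\mathcal N_2)}\,dt\le\nu^{195}.
\end{equation}
A trajectory is called \emph{good} if $|\sin\theta|\ge\eta$ at the times $1,\dots,N$, and if at time $t_1$
\[
z\in\mathcal N_4,\qquad|\sin X|\ge\eta,\qquad|W(z)|\ge\eta^3 .
\]

\begin{lemma}\label{LemStretch}
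To each good trajectory one can associate, measurably, a number $\Lambda$ with $|\Lambda|\ge\nu^{-N/2}$ and with the following property. Let two trajectories stay within distance $\kappa$ of the good one on $[t_0,t_1]$. Write their difference as $(A\xi_1,\xi_2)$, and assume $|\xi_2(t_1)|\le\nu^{1/2}|\xi_1(t_1)|$. Then $|\xi|\le\nu^{-3}|\Lambda\xi_1(t_1)|$ on $[t_0,t_1]$. If $t_0=0$, then
\[
\xi_1(0)=\Lambda\xi_1(t_1)\big(1+O(\nu^{1/3})\big),\qquad|\xi_2(0)|\le\nu^{-1/10}|\xi_1(0)| .
\]
\end{lemma}

\begin{proof}
Let $O_1(r)$ denote a function of time whose $L^1$ norm is $\lesssim r$. Along the good trajectory, \eqref{EqLeading} and \eqref{EqNear} give $\dot z,\dot X=O_1(\nu^{98})$. So it stays in $\mathcal N_3$. By \eqref{EqCubic} and the definition of $\theta$,
\[
\dot\theta=A\varpi h+O_1(\nu^{98}),\qquad\varpi=\tfrac12s^2\sin X,\quad|\varpi|\ge\eta^3,\quad\dot\varpi=O_1(\nu^{98}).
\]
Let $\varsigma$ and $W_1$ be the values of $s\sin X$ and $W(z)$ at time $t_1$. By the mean value theorem, $\xi$ solves a linear system
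\begin{equation}\label{EqPair}
\dot\xi=\left[\begin{pmatrix}0&\varsigma h(t)\\ \mathsf K(t)&0\end{pmatrix}+O_1(\nu^{90})\right]\xi,\qquad\mathsf K=-\nu^{-1}W_1e^{-4t}\sin\theta(t),
\end{equation}
where we used $A\varepsilon=\nu^{-1}$. We call the intervals $|t-i|\le\nu^{1/20}$, $1\le i\le N$, \emph{pauses}, and the complementary intervals \emph{runs}. By Lemma \ref{LemLong}, $h\lesssim\nu^{50}$ on the pauses and $h\gtrsim\nu^{50}e^{-t}$ on the runs.

On a run, the supremum and the total variation of $e^{-4t}/(A\varpi h)$ are $\prec\nu^{50}$. An integration by parts shows that $|\int e^{-4t}e^{\mathrm i\theta}dt|\prec\nu^{50}$ on every subinterval. So $\mathsf K$ has a primitive $\mathsf P=O(\nu^{48})$ there. In the variables $(\xi_1,\xi_2-\mathsf P\xi_1)$, the entry $\mathsf K$ disappears from \eqref{EqPair}, at the cost of an error $O_1(\nu^{47})$. On a pause, the entry $\varsigma h$ is $O_1(\nu^{50})$, and $\mathsf K=O_1(\nu^{-1})$. By Duhamel's formula, the backward propagators across a run and across the $i$-th pause are
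\begin{equation}\label{EqProp}
\begin{pmatrix}1&-\varsigma H\\0&1\end{pmatrix}+O(\nu^{40}),\qquad\begin{pmatrix}1&0\\-k_i&1\end{pmatrix}+O(\nu^{40}).
\end{equation}
Here $H$ is the integral of $h$ over the run, so that $1\lesssim H\prec1$, and $k_i$ is the integral of $\mathsf K$ over the pause.

We now bound $k_i$ from below. On the pause, $\theta(t)=\theta(i)+A\varpi(i)\int_i^th+O(\nu^{48})$. The number $\ell_i=|A\varpi(i)|^{-1/(m+1)}$ lies between $\nu^{1/10}$ and $\nu^{1/11}$. We apply \eqref{EqPhase} with a fixed smooth cut-off around $i$. The part of the integral outside the pause is $\prec\nu^{50}$, by the same integration by parts as above. Hence
\[
\int_{|t-i|\le\nu^{1/20}}e^{-4t}\sin\theta\,dt=c_i'\ell_i\big(\sin\theta(i)+O(\nu^{1/11})\big),\qquad c_i'\gtrsim1 .
\]
Since the trajectory is good, $\nu^{-4/5}\le|k_i|\lesssim\nu^{-1}$.

We apply \eqref{EqProp} backward from $t_1$. The last run multiplies $\xi_1$ by $1+O(\nu^{1/3})$, and leaves $\xi$ in the cone $|\xi_2|\le\nu^{-1/10}|\xi_1|$. Take a vector of this cone across the $i$-th pause, and then across the preceding run, whose integral we call $H_i$. It becomes
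\[
\big(\varsigma H_ik_i\xi_1(1+O(\nu^{1/2})),\ -k_i\xi_1(1+O(\nu^{1/2}))\big).
\]
This vector is again in the cone, as $|\varsigma H_i|\gtrsim\eta^2$. In between, its length is at most $\nu^{-2}|\xi_1|$. The lemma follows with $\Lambda=\prod_{i=1}^N\varsigma H_ik_i$, each factor having modulus at least $\nu^{-1/2}$.
\end{proof}

\subsection{A density which stays mixed}
We go back to the variables of Section \ref{SectEnergy}, and put $r_0=\tau_2^{-2L}$. This length does not depend on $K$.

\begin{proposition}\label{PropMixed}
If $u\in\cU$ satisfies \eqref{EqFollow}, there is an admissible $f$ such that
\begin{equation}\label{EqNontrivial}
\int_\Omega f(\tau_1)\sin(x/r_0)\,dx\,dz\ge\beta/60 .
\end{equation}
\end{proposition}

\begin{proof}
We pair each heavy particle with a light one which approaches it. Particles are labelled by their position $y$ at the final time $\tau_{K+1}$.

By \eqref{EqFollow} and \eqref{EqClose}, condition \eqref{EqNear} holds on each $J_k$, in the variables of each cell. Let $\Omega^g$ be the set of particles which are good at every stage $k\le K$. At stage $k$, being good restricts the position at $N+1$ given times. Each restriction excludes an area $\lesssim\eta_k$, by \eqref{EqSublevel} and because $\p_x\theta$ is nearly constant. The flow preserves area, so $|\Omega\setminus\Omega^g|\le|\Omega|/100$ if $\eta_1$ is small in terms of $N$.

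For $y\in\Omega^g$, let $\Lambda_k(y)$ be given by Lemma \ref{LemStretch}, and let $\Lambda(y)=\prod_{k\le K}\Lambda_k(y)$. Choose $\ell(y)\in\{\pm2^{-n}:n\ge1\}$ with $\ell(y)\Lambda(y)\in(r_0/2,r_0]$. The \emph{partner} of $y$ is $y^*=y+\ell(y)e_x$.

We apply Lemma \ref{LemStretch} to $y$ and $y^*$ at the stages $K,K-1,\dots,1$. Their final difference is horizontal. At time $\tau_k$ its slope is at most $\nu_k^{-1/10}/A_k\le\nu_{k-1}^{1/2}/A_{k-1}$, as the next application requires. For $t\in J_k$, the distance between the two particles is at most
\begin{equation}\label{EqDistance}
2\nu_k^{-3}r_0\prod_{l<k}|\Lambda_l|^{-1}\le2\nu_k^{-3}\tau_{k+1}^{-2L}.
\end{equation}
For $k=1$ this is the definition of $r_0$, and for $k\ge2$ we used $\nu_{k-1}^{N/2}=\tau_{k+1}^{-2L}$. The bound is much smaller than $\kappa_k^2$. So the closeness assumed in the lemma propagates backward by continuity. At time $\tau_1$, the horizontal separation is $\ell\Lambda(1+O(\nu_1^{1/3}))$, which lies in $(r_0/3,1.1r_0)$.

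No point is the partner of more than three particles. Indeed, suppose that $y_1^*=y_2^*$. By \eqref{EqDistance}, both $y_2$ and $y_2^*$ stay close to $y_1$. We may therefore apply the lemma to this pair along $y_1$, and its initial horizontal separation is $\ell(y_2)\Lambda(y_1)(1+O(\nu_1^{1/3}))$. This forces $\ell(y_2)/\ell(y_1)\in\{\frac12,1,2\}$.

Let $\Omega'$ be the set of particles of $\Omega^g$ whose abscissa at time $\tau_1$ satisfies $x/r_0\in[-1,0]+2\pi\bZ$. Then $|\Omega'|\ge|\Omega|/8>1$. We define $f$ by transport from
\[
f(\tau_{K+1})=\frac\beta8\sum_\ell\big(\one_{\Omega'_\ell+\ell e_x}-\one_{\Omega'_\ell}\big),\qquad\Omega'_\ell=\{y\in\Omega':\ell(y)=\ell\}.
\]
Then $|f|\le\beta/2$. If $\mathbf x(t,y)$ is the position of the particle $y$, we have
\[
\int_\Omega f(t)\chi=\frac\beta8\int_{\Omega'}\big(\chi(\mathbf x(t,y^*))-\chi(\mathbf x(t,y))\big)dy .
\]
So \eqref{EqDistance} gives \eqref{EqAdm}. For $t=\tau_1$ and $\chi=\sin(x/r_0)$, the integrand is at least $\frac13\cos(1.1)>0.15$. This gives \eqref{EqNontrivial}.
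\end{proof}

\subsection{Proof of Theorem \ref{ThmMain}}\label{SubProof}
We take $\nu_1$ so small that
\begin{equation}\label{EqWeakStirrers}
\sum_{\text{all }j}a_j\le\min(\epsilon_0,10^{-4})\,\beta .
\end{equation}
Fix $K$. The set $\cU$ is convex and compact in $C([\tau_1,\tau_{K+1}];C^1(\overline\Omega))$. The subset $\mathcal O$ defined by \eqref{EqFollow} is open in it.

For $u\in\mathcal O$, let $\mathcal F(u)$ be the set of admissible $f$ which satisfy \eqref{EqNontrivial}. For $u\in\cU\setminus\mathcal O$, let it be the set of all admissible $f$. This set is convex. It is nonempty, by Proposition \ref{PropMixed} in the first case, and because it contains $0$ in the second. Let $\mathcal S(u)$ be the set of solutions $\hat u$ of the linear problem
\[
\p_t\hat u-\Delta\hat u+\nabla\hat p=-\rho e_z-\gamma\rho\,\p_tu-(1+\gamma\rho)u\cdot\nabla u,\qquad\operatorname{div}\hat u=0,\qquad\hat u(\tau_1)=0,
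\]
with our boundary conditions, where $\rho=f+\sum_{k\le K}\rho^k$ and $f$ ranges over $\mathcal F(u)$. It is nonempty and convex. Since $|\rho|\le\beta$, maximal regularity gives $[\hat u]\le C(\beta+\gamma C_0\beta^2+C_0^2\beta^2)$ when $\gamma\beta\le1$. We fix $C_0=2C$. Then $\mathcal S(u)\subset\cU$ for small $\beta$.

The graph of $\mathcal S$ is closed. Indeed, let $u_n\to u$ and $f_n\in\mathcal F(u_n)$. The flows converge uniformly. Along a subsequence, $f_n(t)$ converges weakly for every $t$ to an admissible function $f$ for $u$. If $u\in\mathcal O$, then $u_n\in\mathcal O$ for large $n$, and \eqref{EqNontrivial} passes to the limit. So $f\in\mathcal F(u)$ in all cases. The right side of the linear problem equals
\[
-\rho e_z-\gamma\big(\p_t(\rho u)+\operatorname{div}(\rho u\otimes u)\big)-u\cdot\nabla u,
\]
and in this form it also passes to the limit.

By the Kakutani--Glicksberg theorem, there is $u\in\mathcal S(u)$. The pair $(\rho,u)$ then solves \eqref{EqNS}. Proposition \ref{PropEnergy} shows that $u\in\mathcal O$, and therefore $f$ satisfies \eqref{EqNontrivial}.

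We now let $K\to\infty$. The bounds $|\rho|\le\beta$, $[u]\le C_0\beta$, \eqref{EqWeakConv} and \eqref{EqNontrivial} do not depend on $K$. By the same compactness, a subsequence converges to a strong solution on $[\tau_1,\infty)$, with $u(\tau_1)=0$, which satisfies \eqref{EqWeakConv} for all times. The velocity is bounded in $C^{1,0.95}$, uniformly continuous in time with values in $C^1$, and square integrable in time with values in $H^1$. Hence $\|u(t)\|_{C^1}\to0$.

Admissible functions have mean zero. So \eqref{EqNontrivial} and \eqref{EqWeakStirrers} show that $\rho_{\rm in}=\rho(\tau_1)$ satisfies
\[
\int_\Omega\Big(\rho_{\rm in}-\frac1{|\Omega|}\int_\Omega\rho_{\rm in}\Big)\sin(x/r_0)\ge\frac\beta{60}-2\pi^210^{-4}\beta\ge\frac\beta{100}.
\]
As $\|\sin(x/r_0)\|_{L^2(\Omega)}\le\pi$, the second bound in \eqref{EqMain} holds initially, and transport preserves it. We finish by shifting the time by $\tau_1$.

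For the Stokes-transport system, we remove the condition $u(\tau_1)=0$ from $\cU$ and take $\hat u=\nabla^\perp\Delta^{-2}\p_x\rho$. Then $[\hat u]\lesssim\beta+C_0\beta^2$. The rest of the proof is unchanged, with $w=0$. \qed

\appendix
\section{Some useful estimates}\label{AppUseful}

By reflection, the Stokes problem in $\Omega$ is the heat equation on the torus, composed with the Leray projector, for fields of mean zero.

\smallskip\noindent\textbf{Elliptic estimates.}
The operator $\Delta^{-2}\p_x$ maps $L^p$ to $W^{3,p}$ for $1<p<\infty$. If $|f|\le1$, the Littlewood--Paley block of $f$ at frequency $2^n$ is $\lesssim\min(1,2^{3n}\|f\|_*)$ in $L^\infty$. Hence, if also $\|f\|_*\le1$,
\begin{equation}\label{EqInterp}
\|\Delta^{-2}\p_xf\|_{C^{2,0.95}}+\|f\|_{W^{-1,40}}\lesssim\|f\|_*^{1/60}.
\end{equation}

\smallskip\noindent\textbf{Maximal regularity} (see \cite{DHP03}).
Let $v$ solve $\p_tv-\Delta v+\nabla p=F$ and $\operatorname{div}v=0$, with our boundary conditions and initial value $v_0$. Uniformly in the length of the time interval,
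\begin{equation}\label{EqMaxReg}
\|\p_tv\|_{L^2_tL^{40}}+\|v\|_{L^2_tW^{2,40}}\lesssim\|F\|_{L^2_tL^{40}}+\|v_0\|_{C^{1,0.95}}.
\end{equation}
If $v_0=0$, the analogous estimate in $L^{100}$ and the exponential decay of the semigroup give $[v]\lesssim\sup_I\|F\|_{L^{100}(I\times\Omega)}$. The norm $[v]$ controls $v$ in $L^\infty_tW^{1.98,100}\subset L^\infty_tC^{1,0.96}$.

\smallskip\noindent\textbf{Transport estimate.}
The quantity $\|\sigma\|_{H^{0.9}}^2$ is a constant multiple of $\int_\R\|\sigma-\sigma(\cdot-y)\|_{L^2}^2|y|^{-2.8}dy$. If $\p_t\sigma=V\p_x\sigma+F$ with $V$ Lipschitz in $x$, differentiation along the characteristics gives
\begin{equation}\label{EqTransport}
\frac d{dt}\|\sigma\|_{H^{0.9}}^2\le C\|\p_xV\|_{L^\infty}\|\sigma\|_{H^{0.9}}^2+2\langle F,\sigma\rangle_{H^{0.9}} .
\end{equation}

\smallskip\noindent\textbf{Stationary phase} (see \cite[Chapter VIII, \S1]{Ste93}).
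Let $h$ be smooth, with a zero of even order $m$ at $t_0$ and no other zero on the support of $\chi\in C_0^\infty$. As $|R|\to\infty$,
\begin{equation}\label{EqPhase}
\int\chi(t)\exp\Big(\mathrm iR\int_{t_0}^th\Big)dt=c\,\chi(t_0)|R|^{-1/(m+1)}+O\big(|R|^{-2/(m+1)}\big).
\end{equation}
Here $c=\int_\R\cos\big(h^{(m)}(t_0)t^{m+1}/(m+1)!\big)dt$ is real and positive. The estimate is uniform over compact families of such functions $h$.

\smallskip\noindent\textbf{The Kakutani--Glicksberg theorem} \cite{Gli52}.
Let $\cU$ be a nonempty compact convex subset of a Banach space. A map with closed graph, from $\cU$ to the nonempty convex subsets of $\cU$, has a fixed point.

\end{document}
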